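\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Zbb}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Ao}{\mathring{A}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Riem}{Riem}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Div}{div}

\title[Instantons with semi-definite intersection form]{Gravitational instantons with a bounded Killing field and semi-definite intersection form}
\author{Claude}
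\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A complete Ricci-flat metric on $S^4\setminus S^1$, $\CP^2\setminus\{\mathrm{pt.}\}$ or $\CP^2\setminus S^1$ with a non-zero bounded Killing field is shown to be Kerr, Taub-bolt or Chen--Teo, respectively. Nothing is assumed about the metric at infinity, and the orbits need not close. The three topologies can moreover be replaced by a condition on the intersection form. If the form of a non-flat, simply connected example is semi-definite and degenerate, the metric is Kerr or Chen--Teo. If it is definite and the fundamental group at infinity is cyclic, the metric is Taub-bolt or multi-Taub--NUT, apart from one explicit sequence of topological types which we leave undecided.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Gravitational instantons, the complete Ricci-flat four-manifolds whose curvature decays at least quadratically, are well understood when they are Hermitian. This paper concerns the conditions on symmetry and topology which force them to be so.

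The closest earlier result is due to Aksteiner, Andersson, Dahl, Nilsson and Simon \cite{AADNS}, who built on \cite{Simon,MarsSimon}. They consider instantons of type ALF-$A_k$ with an isometric circle action whose generator is bounded. They prove that such a space is Kerr if its topology is $S^4\setminus S^1$, Taub-bolt if it is $\CP^2\setminus\{\mathrm{pt.}\}$, and Hermitian if it is $\CP^2\setminus S^1$. M.~Li \cite{Li} later classified the collapsed Hermitian instantons, extending the toric classification of Biquard and Gauduchon \cite{BG}. This identifies the metrics in the third case with those of Chen and Teo \cite{ChenTeo}.

Some restriction on the topology is needed. Li and Sun \cite{LiSun} have constructed simply connected, asymptotically flat, toric instantons which are not Hermitian, for every $b_2\geq3$. They also characterize the Hermitian metrics among the toric ones by their rod structure. The intersection forms of their new examples are degenerate and indefinite. The forms of the classical examples are semi-definite: up to sign they are $(0)$ for Kerr, $(0)\oplus(1)$ for Chen--Teo, $(1)$ for Taub-bolt, and the Cartan matrix $A_{n-1}$ for multi-Taub--NUT with $n\geq1$ centres. Our main result is a converse.

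\begin{thm}\label{thm:main}
Let $(M,g)$ be a complete, simply connected, non-flat, Ricci-flat four-manifold with $b_2(M)<\infty$, which has a non-zero Killing field of bounded norm. Suppose that the intersection form $Q$ on $H_2(M;\Zbb)$ is semi-definite, and that at least one of the following holds.
\begin{enumerate}
\item\label{pt:deg} $Q$ is degenerate.
\item\label{pt:small} $b_2(M)\leq1$.
\item\label{pt:cyc} The fundamental group at infinity is cyclic, and $(b_2(M),|\det Q|)$ is not of the form $(2p-4,2p)$ for an integer $p\geq3$.
\end{enumerate}
Then $(M,g)$ is a multi-Taub--NUT, Kerr, Taub-bolt or Chen--Teo instanton.
\end{thm}

Here Kerr includes Schwarzschild. The proof shows that $M$ is the interior of a compact manifold with connected boundary, and the group in \eqref{pt:cyc} is the fundamental group of that boundary. Comparing intersection forms gives the following.

\begin{cor}\label{cor:main}
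Let $X_k$ be the connected sum of $k\geq0$ copies of $\CP^2$, with $X_0=S^4$. Let $(M,g)$ be complete and Ricci-flat, with a non-zero bounded Killing field.
\begin{enumerate}
\item If $M$ is homeomorphic to $X_k\setminus S^1$, then either $k=0$ and $g$ is Kerr, or $k=1$ and $g$ is Chen--Teo.
\item If $M$ is homeomorphic to $X_k\setminus\{\mathrm{pt.}\}$ with $k\geq1$, then $k=1$ and $g$ is Taub-bolt.
\end{enumerate}
\end{cor}

\begin{remark}
Theorem \ref{thm:main} extends \cite[Theorem 1.1]{AADNS} in three ways. No asymptotic model, curvature decay or volume growth is assumed. The orbits of the Killing field need not be closed, and closed orbits need not form a circle bundle at infinity. Finally, $b_2$ is not prescribed.

In case \eqref{pt:deg} the hypothesis on $Q$ is optimal. Semi-definiteness is necessary for the conclusion, and by \cite{LiSun} it is not automatic. The case $b_2=0$ of the theorem is known even without symmetry, by recent work of Li and Zhang \cite[Corollary 1.2]{LiZhang}.
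\end{remark}

The statement one would like to have is the following.

\begin{conj}\label{conj:full}
Theorem \ref{thm:main} holds without the alternatives \eqref{pt:deg}--\eqref{pt:cyc}.
\end{conj}

We do not prove this. Section \ref{sec:concl} describes the circle actions which remain to be excluded.

Let us indicate the method. The basic tool is the divergence identity of Simon \cite{Simon}, used as in \cite{AADNS}. We rederive it from an Ehlers transformation. In this form its flux through a level set of the Ernst potential is a Gauss--Bonnet integral, up to terms controlled by the divergence itself. The boundary term at infinity can then be evaluated without an expansion of the metric.

The main difficulty in that evaluation is to rule out further collapse of the end. We do so by a differential inequality along the level sets, which exploits the gap between positive and non-positive Euler characteristic. The quantities involved are familiar from three-dimensional potential theory \cite{MW}, and a similar use of the gap occurs in work on Ricci-pinched three-manifolds \cite{HK,BMOP}. Quadratic curvature decay, from which this analysis starts, is supplied by a theorem of Ozuch \cite{Ozuch}. The asymptotic cones of general instantons have just been classified in \cite{LiZhang}, where asymptotic models are also announced. Our argument is independent of that work.

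In \cite{AADNS} the fixed point data are analyzed with the $G$-signature theorem. We instead read off the intersection form from the orbit space, and bound the weights by a maximum principle.

\section{Instantons with a bounded Killing field}\label{sec:killing}

We write $r$ for the distance from a base point, and $c,C$ for positive constants which may change from line to line. We rely on the following two results. The papers \cite{Ozuch,Li} are cited in their preprint versions.

\begin{thm}[{\cite[Theorem A]{Ozuch}, \cite[Theorem 0.8]{CheegerTian}}]\label{thm:Oz}
A complete non-compact Ricci-flat four-manifold with $b_2<\infty$ satisfies $\int|\Riem|^2<\infty$, and consequently $|\Riem|=O(r^{-2})$.
\end{thm}

\begin{thm}[{\cite[\S1]{Li}}]\label{thm:Li}
A complete non-compact Hermitian non-K\"ahler Ricci-flat four-manifold with $\int|\Riem|^2<\infty$ and less than Euclidean volume growth is Kerr, Chen--Teo, Taub-bolt, or Taub--NUT with reversed orientation.
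\end{thm}

\begin{definition}
A \emph{stationary instanton} $(M,g,\xi)$ is a complete, oriented, simply connected, non-flat, Ricci-flat four-manifold with $b_2<\infty$, together with a Killing field $\xi$ such that $\lambda=|\xi|^2$ has supremum $1$.
\end{definition}

From now on $(M,g,\xi)$ is a stationary instanton. A Ricci-flat four-manifold which splits off a line is flat. Hence $\xi$ is not parallel, $M$ is non-compact by Bochner's theorem, and $M$ has one end by the splitting theorem.

Suppose $r(p)=R$ is large. By Theorem \ref{thm:Oz} and the Einstein equation, the pull-back of $R^{-2}g$ by $\exp_p$ has bounded geometry of all orders on a ball of definite size. Interior elliptic estimates therefore hold at scale $r$ with uniform constants.

Let $\cF^\pm=\nabla\xi\pm*\nabla\xi$ and $\sigma^\pm_a=2\cF^\pm_{ab}\xi^b$, and let $\cW^\pm=W\pm*W$, where $W$ is the Weyl tensor. We use full tensor norms. The following local identities are standard, see \cite[\S4]{AADNS}:
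\begin{gather}
d\sigma^\pm=0,\qquad \Div_g\sigma^\pm=|\cF^\pm|^2,\qquad |\sigma^\pm|^2=\lambda|\cF^\pm|^2,\qquad \sigma^++\sigma^-=2\,d\lambda,\label{eq:sigma}\\
\nabla_c\cF^\pm_{ab}=-\cW^\pm_{abcd}\xi^d.\label{eq:nablaF}
\end{gather}

\begin{lemma}[Ernst potentials]\label{lem:ernst}
There are functions $u^\pm\geq0$, tending to $0$ at infinity, such that
\[
du^\pm=-\sigma^\pm,\qquad u^++u^-=2(1-\lambda).
\]
Each of them is positive or vanishes identically. For large $r$ and all $k$,
\begin{equation}\label{eq:harnack}
|\nabla^ku^\pm|\leq C_k\,u^\pm r^{-k}.
\end{equation}
The zero set $F$ of $\xi$ is compact and non-empty.
\end{lemma}

\begin{proof}
Since $\xi$ is bounded and harmonic, $\nabla^k\xi=O(r^{-k})$. By \eqref{eq:sigma}, $2\Delta_g\lambda=|\cF^+|^2+|\cF^-|^2$. When $\Ric\geq0$, the mean of a bounded subharmonic function over $\{r\leq R\}$ tends to its supremum as $R\to\infty$ \cite{PLi}. Together with $|d\lambda|\leq C/r$ and the Bishop--Gromov inequality, this shows that $\lambda\to1$ at infinity. In particular $F$ is compact.

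Solve $-\Delta_gu=|\cF^\pm|^2$ with zero boundary values on an exhaustion of $M$. The solutions increase and lie between $0$ and $2(1-\lambda)$. Let $u^\pm$ be their limit. Then $u^\pm\to0$ and $du^\pm=O(r^{-1})$. The form $\sigma^\pm+du^\pm$ is closed, coclosed and tends to zero, so it vanishes by Bochner's formula and the maximum principle. The formula for $u^++u^-$ follows from \eqref{eq:sigma}, and the dichotomy from superharmonicity.

On the connected set $M\setminus F$ we have the linear equation
\begin{equation}\label{eq:linear}
\Delta_gu^\pm-\lambda^{-1}g(\sigma^\pm,du^\pm)=0 .
\end{equation}
The Harnack inequality and Schauder estimates give \eqref{eq:harnack}. Since $\xi$ is not parallel, one of $u^\pm$ is positive. By \eqref{eq:linear} its maximum can only be attained on $F$, so $F\neq\emptyset$.
\end{proof}

\section{The fixed point set}\label{sec:fixed}

Since $\xi$ has a zero, the closure $\mathbb T$ of its flow is a torus in $SO(4)$, hence $S^1$ or $T^2$. If $\mathbb T=S^1$, we rescale $g$ and $\xi$, keeping $\sup\lambda=1$, so that the flow has period $2\pi$.

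The components of $F$ are points, called \emph{nuts}, and closed surfaces, called \emph{bolts} \cite{GH}. At a nut, the linearized flow rotates two orthogonal planes with speeds $a$ and $\epsilon b$ in an oriented frame. Here $a,b>0$ are the \emph{weights} and $\epsilon=\pm1$ is the \emph{sign}. For $\mathbb T=S^1$ the weights are coprime integers. Bolts occur only for $\mathbb T=S^1$, and their normal planes are rotated with speed $1$. Thus
\begin{equation}\label{eq:Fvalues}
|\cF^+|=2|a+\epsilon b|\ \text{ at a nut},\qquad |\cF^+|=2\ \text{ on a bolt}.
\end{equation}
We call a component of $F$ a \emph{source} if it is a bolt or a positive nut.

\subsection{Structure of the fixed point set}

Suppose first that $\mathbb T=S^1$. We use the description of the orbit space in \cite{Fintushel}. The space $N=M/S^1$ is a simply connected three-manifold with one end. Its boundary consists of the bolts, and the nuts are interior points.

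The orbits with non-trivial finite isotropy form a one-manifold in $N$ which stays away from the bolts. We call its components \emph{edges}, and the order $w\geq2$ of the isotropy group is the weight of the edge. Each weight $w\geq2$ of a nut corresponds to an edge of weight $w$ ending there.

If an edge joins nuts with data $(\epsilon,a,w)$ and $(\epsilon',a',w)$, then its closure is the image of an invariant sphere. The normal weights at the two poles agree modulo $w$, so that
\begin{equation}\label{eq:congr}
\epsilon a+\epsilon'a'\equiv0\pmod w,
\end{equation}
as in \cite[Lemma 3.5]{Jang}.

\begin{lemma}\label{lem:edges}
Every bolt is a sphere, and every edge has at least one end at a nut.
\end{lemma}

\begin{proof}
Since $H_1(N)=0$, any two cycles on $\partial N$ bound in $N$ and so have intersection number zero. This proves the first claim.

An edge $E$ which ends at no nut is a properly embedded circle or line. A closed connected oriented surface in the interior of $N$ separates $N$, and one side is compact. Its intersection number with $E$ is therefore zero. The exact sequence of $(N,N\setminus E)$ now shows that $H_1(N\setminus E)\cong\Zbb$, generated by the meridian.

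Let $S\subset M$ be the surface over $E$. The map $H_1(M\setminus S)\to H_1(N\setminus E)$ is onto, and sends the meridian of $S$ to $\pm w$ times the generator. Hence $H_1(M)$ maps onto $\Zbb/w$, a contradiction.
\end{proof}

An edge which runs from a nut to infinity is called a \emph{ray}. By the lemma, the nuts and edges form finitely many \emph{chains}. A chain is either cyclic or linear. A linear chain has a sequence of weights $(w_0,\dots,w_k)$, $k\geq1$, and its $i$th nut has weights $w_{i-1},w_i$. Each of $w_0,w_k$ is either $1$ or the weight of a ray.

Suppose next that $\mathbb T=T^2$. Then $M/T^2$ is a surface with boundary, whose corners are the nuts \cite{OR}. It is simply connected and has one end, so it is a closed half-plane. Hence all nuts lie on a single linear chain $(w_0,\dots,w_k)$ with two rays. The weights are now positive real numbers, and $\xi$ has period $2\pi/w_i$ over the $i$th edge.

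In both cases we set
\begin{equation}\label{eq:chiinf}
\chi_\infty=2-\sum_{\text{rays}}\Big(1-\frac1w\Big).
\end{equation}

\begin{lemma}\label{lem:halfflat}
If $u^+\equiv0$, then $(M,g)$ is multi-Taub--NUT.
\end{lemma}

\begin{proof}
By \eqref{eq:sigma} and \eqref{eq:nablaF}, $\cF^+$ and $\cW^+$ vanish. So $M$ is hyperk\"ahler and $\xi$ is tri-Hamiltonian. By \eqref{eq:Fvalues} every fixed point is a nut with $a=b$, so the flow is periodic. A complete hyperk\"ahler four-manifold with a tri-Hamiltonian circle action is given by the Gibbons--Hawking ansatz on $\mathbb R^3$, with potential
\[
\lambda^{-1}=\text{const.}+\sum_i\frac1{2|\mathbf x-\mathbf x_i|},
\]
see \cite{Bielawski} and \cite[Theorem 3.1]{Swann}. The centres $\mathbf x_i$ correspond to the finitely many nuts, and the constant is $1$ because $\lambda\to1$.
\end{proof}

\subsection{The intersection form}

\begin{lemma}\label{lem:form}
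Suppose that $Q$ is negative semi-definite. Then there is at most one source. If $\mathbb T=S^1$ and there is a positive nut, then
\begin{equation}\label{eq:charge}
e:=\sum_{\text{\rm nuts}}\frac{\epsilon}{ab}\geq0 .
\end{equation}
\end{lemma}

\begin{proof}
If $\mathbb T=T^2$, pass to a circle subgroup whose direction is close to that of $\xi$. The nuts remain isolated fixed points with the same signs, so it is enough to treat circle actions.

Over an arc of free orbits joining two components of the fixed point set lies a $2$-cycle $\Sigma$. We compute $\Sigma\cdot\Sigma$ using a nearby arc which meets the first only at those end points that are nuts. Near a nut, choose coordinates in which the action is $(e^{iat}z_1,e^{ibt}z_2)$. These are positively oriented exactly when $\epsilon=1$. The two cycles can be taken to be curves $z_1^b=\zeta z_2^a$ with different constants $\zeta$, so the nut contributes $\epsilon ab$.

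Thus $\Sigma\cdot\Sigma>0$ if the arc joins two positive nuts, or a positive nut and a bolt. If it joins two bolts, then $\Sigma\cdot\Sigma=0$ while $\Sigma$ meets each of the two bolts once. All three cases contradict $Q\leq0$.

Now join the positive nut, with weights $a_0,b_0$, to the negative nuts, with weights $a_j,b_j$, by arcs with disjoint interiors. The resulting cycles satisfy
\[
\Sigma_j\cdot\Sigma_l=a_0b_0-\delta_{jl}a_jb_j .
\]
With $S=\sum_{j\geq1}1/(a_jb_j)$, the class $\sum_j\Sigma_j/(a_jb_j)$ has square $a_0b_0S^2-S$. Hence $S\leq1/(a_0b_0)$.
\end{proof}

\section{Divergence identities}\label{sec:div}

In Sections \ref{sec:div} and \ref{sec:int} and in Appendix \ref{sec:app} we assume $u^+>0$, and write
\[
u=u^+,\qquad x=1-u,\qquad \varrho=1/u,\qquad v=|\cF^+|,\qquad s=v/u^2 .
\]
The metric and $\xi$ are real analytic. So $u$ is analytic and $\{v>0\}$ is dense.

\subsection{The quotient}

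On $M\setminus F$ write $g=\lambda\theta^2+\lambda^{-1}\gamma$, where $\theta=\lambda^{-1}g(\xi,\cdot)$ and $\gamma$ is a metric on the local quotients by the flow. For invariant functions, and invariant one-forms annihilating $\xi$, unmarked norms and operators will refer to $\gamma$. In particular $|dx|=v$ and $|d\varrho|=s$.

Invariant regions and hypersurfaces of $M$ are given the measures $\theta\wedge d\mathrm{vol}_\gamma$ and $\theta\wedge dA_\gamma$. With this convention, the flux of such a one-form is the same for $\gamma$ and for $g$. The divergence theorem holds on regions and on closed hypersurfaces, whether or not the orbits close.

Call $(f,\bar f)$ an \emph{Ernst pair} if $h=2/(f+\bar f)$ is positive and
\begin{equation}\label{eq:pair}
\Delta f=h|df|^2,\qquad\Delta\bar f=h|d\bar f|^2,\qquad \Ric_\gamma=\tfrac14h^2(df\otimes d\bar f+d\bar f\otimes df).
\end{equation}
The reduced Einstein equations (see \cite{GH} or \cite[Appendix C]{AADNS}) say that
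\[
(f_1,\bar f_1)=(x,\,1-u^-),\qquad h_1=1/\lambda,
\]
is an Ernst pair. Since $2-u^-=u+2\lambda$, substitution shows that so is its Ehlers transform
\[
(f_2,\bar f_2)=\Big(\varrho,\,-\frac1{2-u^-}\Big),\qquad h_2=\frac{u(u+2\lambda)}{\lambda}.
\]

For an Ernst pair, put $m=|df|$ and
\[
B=\tfrac12h^2(df-d\bar f)=dh+h^2df,\qquad L=\Delta-h\langle df,d\,\cdot\,\rangle,\qquad \Psi=h\,dm-mB .
\]
By \eqref{eq:pair} we have $Lf=0$ and $\Div B=0$. So for every invariant function $\phi$,
\begin{equation}\label{eq:divL}
\Div(h\,d\phi-\phi B)=hL\phi .
\end{equation}

Where $m>0$, let $n=\nabla f/m$. Let $H$, $\Ao$ and $K$ be the mean curvature, trace-free second fundamental form and Gauss curvature of the level sets of $f$ in the quotient. These are the same for our two pairs. We write $\nabla^T$ for the tangential gradient, a subscript $n$ for the normal derivative, and $R$ for the scalar curvature of $\gamma$.

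\begin{prop}[Divergence identity]\label{prop:div}
For an Ernst pair, the following hold where $m>0$:
\begin{gather}
H=hm-\frac{m_n}{m},\qquad \Ric_\gamma(n,n)=R,\qquad 2K=\tfrac12H^2-|\Ao|^2-R,\label{eq:gauss}\\
\Div\Psi=hLm=\frac hm\Big(|\nabla^Tm|^2+\tfrac12m_n^2+m^2|\Ao|^2\Big)=:\cD,\label{eq:divid}\\
\Psi(n)=-2K+\frac{m_n^2}{2m^2}-|\Ao|^2 .\label{eq:flux}
\end{gather}
\end{prop}

\begin{proof}
The formula for $H$ is the equation $\Delta f=hm^2$. From \eqref{eq:pair},
\[
R=\Ric_\gamma(n,n)=\tfrac12h^2m\bar f_n=-mh_n-\tfrac12h^2m^2,
\]
and the Gauss equation gives the rest of \eqref{eq:gauss}. Bochner's formula now reads
\[
m\Delta m+|dm|^2=|\nabla^2f|^2+2hm^2m_n-\tfrac12h^2m^4,
\]
where
\[
|\nabla^2f|^2=m_n^2+2|\nabla^Tm|^2+m^2|\Ao|^2+\tfrac12(hm^2-m_n)^2 .
\]
Together with \eqref{eq:divL} this proves \eqref{eq:divid}. Finally,
\[
\Psi(n)=hm_n-mh_n-h^2m^2=hm_n+R-\tfrac12h^2m^2,
\]
and eliminating $R$ by \eqref{eq:gauss} gives \eqref{eq:flux}.
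\end{proof}

We use subscripts $1,2$ for the objects belonging to the two pairs. A short calculation gives
\begin{equation}\label{eq:Psi12}
\Psi_2=\Psi_1+2\,d(v/u),\qquad \Psi_1=\lambda^{-1}dv-vB_1 .
\end{equation}
The form $\Psi_2$ is twice the current $\Psi^+$ of \cite{AADNS}, and \eqref{eq:divid} for the second pair is Simon's identity.

\subsection{The singular term}

Set $dm=0$ and $\cD=0$ on $\{m=0\}$. For $\eta>0$ the function $m_\eta=(m^2+\eta^2)^{1/2}$ is smooth. On $\{m>0\}$ it satisfies $Lm_\eta\geq(m/m_\eta)Lm$, and so $Lm_\eta\geq0$ everywhere by density. Moreover $dm_\eta\to dm$ pointwise and locally boundedly as $\eta\to0$. Applying \eqref{eq:divL} to $m_\eta$, we obtain
\begin{equation}\label{eq:stokes}
\int_\Omega\cD\leq\int_{\partial\Omega}\Psi(\nu)
\end{equation}
for every compact invariant domain $\Omega\subset M\setminus F$ with smooth boundary and outward normal $\nu$.

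\section{Integrating the divergence identity}\label{sec:int}

\subsection{Contribution from infinity}

The following proposition replaces the ALF assumption. It is proved in Appendix \ref{sec:app}.

\begin{prop}[The end]\label{prop:end}
The volume growth of $M$ is cubic. Outside a compact set, $u$ has no critical points and its level sets $Y$ are connected. Moreover:
\begin{enumerate}
\item $\chi_\infty>0$.
\item The outward flux of $\Psi_2$ through $Y$ tends to $-8\pi^2\chi_\infty$ as $u\to0$.
\item If $\mathbb T=S^1$, then $Y/S^1$ is a sphere with one cone point of order $w$ for each ray of weight $w$. If there are exactly two rays, their weights are equal.
\end{enumerate}
\end{prop}

\subsection{Contribution from the fixed point set}

Let $(z_1,z_2)$ be normal coordinates at a nut $P$, and put $\rho=|z|$. To leading order,
\begin{equation}\label{eq:nutmodel}
\lambda=a^2|z_1|^2+b^2|z_2|^2,\qquad u^\pm(P)-u^\pm=(a\pm\epsilon b)(a|z_1|^2\pm\epsilon b|z_2|^2).
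\end{equation}
Hence $B_1=\epsilon ab\,\lambda^{-2}d(\rho^2)+O(\rho^{-2})$. Its flux out of a small sphere about $P$ is
\begin{equation}\label{eq:nutflux}
4\pi^2\epsilon ab\int_0^1\frac{dt}{(a^2t+b^2(1-t))^2}=\frac{4\pi^2\epsilon}{ab}.
\end{equation}

By \eqref{eq:nablaF} we have $|dv|_g=O(\rho)$. This holds also when $v(P)=0$, which happens at a negative nut with $a=b$. So by \eqref{eq:Fvalues} and \eqref{eq:Psi12}, the flux of $\Psi_2$ out of a small sphere tends to $-8\pi^2Z(P)$, where
\[
Z(P)=\frac{\epsilon|a+\epsilon b|}{ab}=
\begin{cases}1/a+1/b,&\epsilon=1,\\ -|1/a-1/b|,&\epsilon=-1.\end{cases}
\]

For a bolt we use the local computation in \cite[\S6.1]{AADNS}. In our normalization it states that the flux of $\Psi_2$ out of the tube $\{\lambda<\eta\}$ about a bolt tends, as $\eta\to0$, to $-8\pi^2$ times the Euler characteristic of the bolt. By Lemma \ref{lem:edges} the limit is $-16\pi^2$.

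\begin{prop}\label{prop:defect}
The number
\[
\delta=2n_{\text{\rm bolts}}+\sum_{\text{\rm nuts}}Z(P)-\chi_\infty
\]
is non-negative. If $\delta=0$, then $(M,g)$ is Kerr, Chen--Teo, Taub-bolt or Taub--NUT.
\end{prop}

\begin{proof}
Applying \eqref{eq:stokes} on an exhaustion of $M\setminus F$ gives $\int\cD_2\leq8\pi^2\delta$. If $\delta=0$, then $s$ is a positive constant. By the local characterization in \cite[\S5.1]{AADNS}, $\cW^+$ is then a nowhere vanishing multiple of the trace-free part of $\cF^+\otimes\cF^+$. So $g$ is Hermitian and not K\"ahler \cite{Derdzinski}. Since the volume growth is cubic, Theorem \ref{thm:Li} applies.
\end{proof}

\subsection{A bound on the weights}

\begin{lemma}\label{lem:max}
Suppose that there is exactly one source, and let $v_0$ be the value of $v$ there. Then $2|a-b|<v_0$ at every negative nut.
\end{lemma}

\begin{proof}
Since $du=0$ on $F$, the function $u$ has a constant value $u_0$ on the source. Let $\phi$ be either $u-u_0$ or $v-v_0u/u_0$. In both cases $\phi$ vanishes on the source and has a non-positive limit at infinity. Where $\phi$ is positive it is smooth, and $L_1\phi\geq0$ there, away from $F$.

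For $\eta>0$ let $\psi=\max(\phi-\eta,0)^3$. This is an invariant $C^2$ function with compact support, which vanishes near the source and satisfies $L_1\psi\geq0$. By \eqref{eq:divL} and \eqref{eq:nutflux},
\[
0\leq\int_{M\setminus F}\lambda^{-1}L_1\psi=-4\pi^2\sum_{\text{negative nuts}}\frac{\psi(P)}{ab}\leq0 .
\]
Thus $L_1\psi=0$. This forces $d\phi=0$ on $\{\phi>\eta\}$, and so that set is empty.

We conclude that $u\leq u_0$ and $v\leq v_0u/u_0$. At a negative nut with $a\neq b$, the Hessian of $u$ is indefinite by \eqref{eq:nutmodel}. So $u<u_0$ and $2|a-b|=v<v_0$ there. If $a=b$ there is nothing to prove.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

By a \emph{negative line} we mean a linear chain which has two rays and only negative nuts.

\begin{lemma}\label{lem:count}
Suppose that $u^+>0$ and that there is at most one source. Then there is exactly one source. If there is no negative line, then $\delta=0$.
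\end{lemma}

\begin{proof}
Without a source we would have $\delta\leq-\chi_\infty<0$, contrary to Proposition \ref{prop:defect}.

For a chain $\Gamma$, let $c(\Gamma)$ be the sum of $Z$ over its nuts, increased by $(1-1/w_0)+(1-1/w_k)$ if $\Gamma$ is linear. By \eqref{eq:chiinf},
\[
\delta=2n_{\text{bolts}}-2+\sum_\Gamma c(\Gamma).
\]
If a linear chain contains the positive nut, with weights $w_{i-1},w_i$, the triangle inequality gives
\[
\sum_{P\in\Gamma} Z(P)\leq\frac1{w_{i-1}}+\frac1{w_i}-\Big|\frac1{w_{i-1}}-\frac1{w_0}\Big|-\Big|\frac1{w_i}-\frac1{w_k}\Big|\leq\frac1{w_0}+\frac1{w_k}.
\]
So $c(\Gamma)\leq2$. The same bound is clear for a cyclic chain containing the positive nut.

A cyclic chain of negative nuts has $c(\Gamma)\leq0$. So does a linear chain of negative nuts with an end of weight $1$, again by the triangle inequality. If there is no negative line, it follows that $\delta\leq0$, whether the source is a nut or a bolt. Hence $\delta=0$.
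\end{proof}

\begin{lemma}\label{lem:line}
Suppose that $u^+>0$, that $Q$ is negative semi-definite, and that there is a negative line $\Lambda$. Then $\mathbb T=S^1$, and the unique source is a nut $P_0$.

If there are only two rays, then $P_0$ has weights $(1,1)$, all other nuts lie on $\Lambda$, and the weights of $\Lambda$ are
\begin{equation}\label{eq:exc}
(p,\,p-1,\dots,3,\,2,\,3,\dots,p-1,\,p)
\end{equation}
for some $p\geq3$. In this case $b_2(M)=2p-4$ and $|\det Q|=2p$.
\end{lemma}

\begin{proof}
By Lemmas \ref{lem:form} and \ref{lem:count} there is exactly one source. If $\mathbb T=T^2$, it lies on the only chain, so there is no negative line. If the source is a bolt, then $v_0=2$. Lemma \ref{lem:max} then gives $a=b=1$ at all nuts, so there are no rays. This proves the first claim.

Suppose now that the only rays are those of $\Lambda$. We show that the sum of $\epsilon/(ab)$ over any other chain is an integer. If $aa^*\equiv1\pmod b$ and $bb^*\equiv1\pmod a$, then
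\[
\frac{\epsilon}{ab}\equiv\frac{\epsilon b^*}{a}+\frac{\epsilon a^*}{b}\pmod\Zbb .
\]
By \eqref{eq:congr}, the two terms belonging to an edge cancel modulo $\Zbb$. The remaining terms have denominator $1$, so the sum is an integer.

The contribution of $\Lambda$ to \eqref{eq:charge} is negative, as is that of every other chain not containing $P_0$. So the chain of $P_0$ contributes a positive integer, which is at most $1/(a_0b_0)$. Hence $a_0=b_0=1$, and $P_0$ is alone on its chain. A further chain would contribute at most $-1$ and make $e$ negative, so there is none.

Now $v_0=4$, and Lemma \ref{lem:max} shows that adjacent weights of $\Lambda$ differ by at most $1$. Being coprime and at least $2$, they differ by exactly $1$. At a turning point of the sequence we have $w_{i-1}=w_{i+1}=w_i\pm1$, and \eqref{eq:congr} forces $w_i=2$. So every turning point is a minimum, and there is at most one. Since $w_0=w_k$ by Proposition \ref{prop:end}, we obtain \eqref{eq:exc}.

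By Proposition \ref{prop:end}, $M$ is equivariantly the interior of a compact simply connected manifold with connected boundary $Y$. Therefore
\begin{equation}\label{eq:top}
1+b_2(M)=\chi(M)=\chi(F),\qquad H_1(Y;\Zbb)\cong\operatorname{coker}Q .
\end{equation}
There are $2p-3$ nuts, so $b_2(M)=2p-4$. By Stokes' theorem applied to $\theta\wedge d\theta$, the Euler number of the Seifert fibration of $Y$ is the sum of those of the small spheres about the nuts. Up to sign it is
\[
e=1-2\sum_{j=2}^{p-1}\frac1{j(j+1)}=\frac2p .
\]
There are two exceptional fibres, both of order $p$. Hence $|\det Q|=|H_1(Y;\Zbb)|=p^2e=2p$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Orient $M$ so that $Q$ is negative semi-definite. If $u^+\equiv0$, Lemma \ref{lem:halfflat} applies. So assume $u^+>0$. If there is no negative line, the theorem follows from Lemmas \ref{lem:form} and \ref{lem:count} and Proposition \ref{prop:defect}.

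Suppose there is a negative line $\Lambda$. By Lemma \ref{lem:line}, $\mathbb T=S^1$ and the source is a nut $P_0$. Since $\chi_\infty>0$, there are two or three rays. With two rays, Lemma \ref{lem:line} contradicts each of \eqref{pt:deg}--\eqref{pt:cyc}.

With three rays, $Y$ is Seifert fibred over a spherical orbifold with three cone points. Its fundamental group is then finite and not cyclic \cite[\S6.2]{Orlik}. This contradicts \eqref{pt:cyc}, and by \eqref{eq:top} it also contradicts \eqref{pt:deg}.

In the remaining case \eqref{pt:small}, formula \eqref{eq:top} shows that $F$ consists of $P_0$ and a single nut $P_1$ on $\Lambda$. Reverse the orientation of $M$. Then $P_1$ is the only source, and the new $u^+$ is positive by \eqref{eq:Fvalues}. The chain of $P_0$ has only one ray, so there is now no negative line. Lemma \ref{lem:count} and Proposition \ref{prop:defect} complete the proof. \qed

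\section{Concluding remarks}\label{sec:concl}

The proof establishes Conjecture \ref{conj:full} whenever the Killing field has a non-closed orbit or a bolt. A counterexample, oriented so that $Q\leq0$, would have a circle action with isolated fixed points, exactly one positive nut, and a negative line. Either its end would be a non-cyclic quotient of $S^3$, or its weights would be those of Lemma \ref{lem:line}.

For the weights \eqref{eq:exc} one finds $\delta=1$, so the divergence identity gives neither rigidity nor a contradiction. At the nuts of the line we have $v=v_0/2$. To exclude these actions it would thus be enough to improve Lemma \ref{lem:max} by a factor of two along a negative line. We have not been able to do this.

\appendix

\section{Asymptotics at infinity}\label{sec:app}

Here we prove Proposition \ref{prop:end}. We consider level sets $Y$ of $x$ at values close to $1$. They are compact, and lie in the region where $\frac12\leq\lambda\leq1$ and \eqref{eq:harnack} holds. The critical values below $1$ are isolated, since $x$ is analytic \cite{Soucek}.

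\subsection*{Step 1: The level sets}

Let $t>0$ be a small regular value of $u$. Since $u$ is superharmonic and $M$ has one end, $\{u<t\}$ is connected. Each component of $\{u>t\}$ meets $F$, by \eqref{eq:linear}. For small $t$ one component contains all of $F$, so $\{u>t\}$ is connected too. As $H_1(M)=0$, the Mayer--Vietoris sequence shows that $Y=\{u=t\}$ is connected.

Put $\chi=(4\pi^2)^{-1}\int_YK$. If $\mathbb T=S^1$, this is the orbifold Euler characteristic of $Y/S^1$. By Lemma \ref{lem:edges}, only finitely many orders of cone points can occur.

If $\mathbb T=T^2$, then $Y/T^2$ is an arc from one ray to the other. The quotient metric on $Y$ has the form $d\ell^2+\beta(\ell)^2d\varphi^2$, so that $K\,dA_\gamma=-\beta''d\ell\wedge d\varphi$. At an end of weight $w$, normalize $d\varphi$ to have period $2\pi$ on the isotropy circle. Then $|\beta'|=1$ at that end, and $\theta\wedge d\varphi$ has integral $4\pi^2/w$ over a principal orbit. Hence $\chi=1/w_0+1/w_k=\chi_\infty$.

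In both cases there is $\chi_0>0$ such that every regular level satisfies
\begin{equation}\label{eq:gap}
\chi\leq0\qquad\text{or}\qquad\chi\geq\chi_0 .
\end{equation}

\subsection*{Step 2: Upper bounds}

Let $\Phi(x)=\int_Yv$ be the flux of $dx$. Since $\Delta x=v^2/\lambda$, we have $\Phi(x_2)-\Phi(x_1)\leq2\int_{x_1}^{x_2}\Phi$. So $\Phi$ is bounded as $x\to1$. We also have $|R|\leq2v|\cF^-|$ and $\cF^\pm\to0$. Thus
\begin{equation}\label{eq:small}
G(x):=\int_Yv^2\to0,\qquad\int_Y|R|\to0\qquad\text{as }x\to1 .
\end{equation}

By \eqref{eq:harnack},
\begin{equation}\label{eq:sr}
s\leq C\varrho/r .
\end{equation}
So for each $\eta>0$ the function $s-\eta\varrho$ is negative near infinity. It is an $L_2$-subsolution where it is positive. Apply the maximum principle outside a fixed level set and let $\eta\to0$. This bounds $s$, and therefore also $|d\varrho|_g$. We obtain
\begin{equation}\label{eq:sbdd}
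s\leq C,\qquad \varrho\leq Cr,\qquad \int_Ys=\varrho^2\Phi\leq C\varrho^2 .
\end{equation}

\subsection*{Step 3: A lower bound in the mean}

We claim that
\begin{equation}\label{eq:lower}
G\geq cu^2 .
\end{equation}
Put $J=\int_YHv$, $\cH=\int_YH^2$ and $q=J/G$. By Cauchy--Schwarz, $\cH\geq q^2G$.

As $x$ increases, the level sets move with normal speed $1/v$. By \eqref{eq:gauss}, along this flow
\[
v'=v/\lambda-H,\qquad H'=-\Delta_Y(1/v)-(H^2-2K)/v .
\]
So at regular values $G'=2\int_Yv^2/\lambda-J$, and
\begin{gather}
(2-q)G\leq G'\leq(4-q)G,\label{eq:Gprime}\\
J'=\int_Y\Big(2K-|\nabla^T\log v|^2+\frac{Hv}{\lambda}-H^2\Big)\leq8\pi^2\chi+2\sqrt{\cH G}-\cH .\label{eq:Jprime}
\end{gather}

Consider next a critical value $x_*$. The function $G$ is the flux of the Lipschitz form $v\,dx$, so it extends continuously to $x_*$. It is positive there, because by Hopf's lemma every level set contains a regular point. The function $J$ is the flux of $\lambda^{-1}v\,dx-dv$. Since $L_1v_\eta\geq0$, the divergence of $\lambda^{-1}v\,dx-dv_\eta$ is locally bounded above, uniformly in $\eta$. Hence
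\[
\limsup_{x\downarrow x_*}J\leq\liminf_{x\uparrow x_*}J,
\]
and so $q$ has no upward jumps.

Let $c_0=2\pi^2\chi_0$. We show that at regular values close to $1$,
\begin{equation}\label{eq:qprime}
q'\leq0\qquad\text{whenever } q\geq1\text{ and }q^2G\leq c_0 .
\end{equation}
By \eqref{eq:Gprime} it suffices to prove $J'\leq(2q-q^2)G$. We use \eqref{eq:gap}.

If $\chi\leq0$, the inequality follows from \eqref{eq:Jprime}, since $2\sqrt{\cH G}-\cH$ decreases in $\cH$ for $\cH\geq G$.

If $\chi\geq\chi_0$, then \eqref{eq:gauss} and \eqref{eq:small} give $8\pi^2\chi\leq\frac12\cH+2\pi^2\chi_0$. Hence $\cH\geq12\pi^2\chi$. As $G\to0$, it follows that
\[
J'\leq-\tfrac13\cH+2\sqrt{\cH G}\leq-\tfrac16\cH\leq-c_0\leq-q^2G .
\]
This proves \eqref{eq:qprime}.

Restrict to values of $x$ so close to $1$ that $36G\leq c_0$. Since $(\log G)'\geq2-q$ and $G\to0$, the function $q$ is not bounded above on any interval $(x_1,1)$.

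If $q(x_1)\leq5$ at a regular value, then \eqref{eq:qprime} keeps $q\leq5$ on $(x_1,1)$, which is impossible. So $q>5$, and $G$ decreases. If $q^2G<c_0$ at a regular value, then by \eqref{eq:qprime} neither $q$ nor $G$ increases afterwards, which is again impossible.

Therefore $q^2G\geq c_0$, and $G'\leq-qG/5\leq-\sqrt{c_0G}/5$. Integrating from $x$ to $1$ gives \eqref{eq:lower}.

\subsection*{Step 4: Volume growth}

Inequality \eqref{eq:lower} says that $\int_Ysv\geq c$. Both $s$ and $\int_Yv$ are bounded. So there is $c_1>0$ such that on every regular level
\begin{equation}\label{eq:good}
\int_{Y\cap\{s\geq2c_1\}}v\geq c .
\end{equation}
By the coarea formula, the integral of $v^2$ over $\{t\leq u\leq2t,\ s\geq2c_1\}$ is at least $ct$. On this set $v\leq Ct^2$, and $r\leq C/t$ by \eqref{eq:sr}. Hence
\begin{equation}\label{eq:vol}
\Vol\{r\leq T\}\geq cT^3\qquad\text{for large }T .
\end{equation}

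\subsection*{Step 5: Integrability of $\cD_2$}

Let $I(\varrho)$ be the flux of $\Psi_2$ through $Y$. Choose a smooth function $\psi\geq0$ supported in $[T,2T]$, with $\int\psi=1$, $\psi\leq C/T$ and $|\psi'|\leq C/T^2$. Since $\Div(h_2d\varrho)=\langle B_2,d\varrho\rangle$, integration by parts gives
\[
\int\psi I\,d\varrho=\int_M\psi(\varrho)\langle\Psi_2,d\varrho\rangle=-\int_Ms\big(\psi'h_2s^2+2\psi\langle B_2,d\varrho\rangle\big).
\]
We have $h_2\leq C/\varrho$ and $|B_2|\leq C/\varrho^2$. So the right hand side is at most
\[
CT^{-3}\int_{\{T\leq\varrho\leq2T\}}s^2,
\]
which is bounded by \eqref{eq:sbdd} and the coarea formula. Thus $I\leq C$ along a sequence of regular levels tending to infinity. By \eqref{eq:stokes}, $\cD_2$ is integrable on the end.

\subsection*{Step 6: Pointwise estimates}

The tensors $d(s^2)$ and $s^5\Ao$ are polynomial in $d\varrho$ and $\nabla^2\varrho$. Hence
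\[
E=|d(s^2)|^2+|s^5\Ao|^2
\]
is smooth. By \eqref{eq:harnack} and \eqref{eq:sbdd} we have $\nabla^k\varrho=O(r^{1-k})$, so $|dE|\leq Cr^{-3}$. Since $h_2\geq2u\geq c/r$ and $s$ is bounded, we also have $E\leq Cr\cD_2$.

Fix a small $\eta>0$, and suppose that $E\geq\eta r^{-2}$ at a distant point. Then $\cD_2\geq c\eta r^{-3}$ on a ball of radius $c\eta r$ about that point. This ball has volume at least $c\eta^4r^3$, by \eqref{eq:vol} and Bishop--Gromov. By Step 5 this cannot happen at arbitrarily distant points. Hence
\begin{equation}\label{eq:decay}
r^2E\to0\qquad\text{at infinity}.
\end{equation}

On a regular level $Y$, the set $Y\cap\{s\geq c_1\}$ lies in $\{c\varrho\leq r\leq C\varrho\}$, by \eqref{eq:sr} and \eqref{eq:sbdd}. This annulus is covered by a bounded number of balls of radius $c\varrho/2$ centred in it. On each ball the oscillation of $s^2$ is $o(1)$, by \eqref{eq:decay}. So the image of $Y\cap\{s\geq c_1\}$ under $s^2$ has measure $o(1)$.

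But $Y$ is connected, and $\max_Ys\geq2c_1$ by \eqref{eq:good}. It follows that $s\geq c_1$ on all distant regular levels, and that the oscillation of $s$ on $Y$ tends to zero. By continuity, $s\geq c_1$ outside a compact set.

\subsection*{Step 7: Conclusion}

We have shown that $u$ has no critical points on the end, and that $\varrho$ is comparable to $r$ there. By \eqref{eq:sbdd}, $Y$ has measure $O(\varrho^2)$. Together with \eqref{eq:vol}, this proves cubic volume growth.

By \eqref{eq:decay}, $ds$ and $\Ao$ are $o(\varrho^{-1})$. So \eqref{eq:flux} gives $I=-8\pi^2\chi+o(1)$. Further, $\varrho h_2\to2$ and $R=o(\varrho^{-2})$. So \eqref{eq:gauss} gives
\[
\varrho^2K=s^2+o(1).
\]
Thus $K>0$, $\chi>0$, and $\max_YK/\min_YK\to1$. For $\mathbb T=T^2$ this finishes the proof, since $\chi=\chi_\infty$ by Step 1.

Let $\mathbb T=S^1$. The end is equivariantly a product, so by Lemma \ref{lem:edges} the cone points of $Y/S^1$ correspond to the rays. The underlying surface is orientable and $\chi>0$. So it is a sphere, and $\chi=\chi_\infty$.

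Suppose there are exactly two rays, with weights $p\leq p'$. The Gauss--Bonnet theorem, and area comparison from the cone point of order $p'$, give
\[
\frac{2\pi(1/p+1/p')}{\max_YK}\leq\operatorname{Area}(Y/S^1)\leq\frac{4\pi}{p'\min_YK}.
\]
Letting $Y$ tend to infinity yields $p'\leq p$. This proves Proposition \ref{prop:end}. \qed

\end{document}
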